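\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pf}{\mathcal{P}_f}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tape}{\mathsf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\action}{\curvearrowright}

\title[Extensive amenability on minor-free graphs]{Wobbling groups, separators, and the recurrence criterion for extensive amenability on minor-free graphs}
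\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a bounded degree graph $X$ is recurrent, then its wobbling group $W(X)$ acts extensively amenably on $X$. Garban proved a converse for diffuse measures on $W(X)$ and asked whether the converse holds for extensive amenability itself. We prove that it does for every graph that excludes a finite minor, in particular for every planar graph, and more generally for every graph satisfying a weighted separator inequality. Transience may be arbitrarily close to failing, and the graph need not contain a transient tree. The obstruction passes to every space that receives a Lipschitz map with uniformly finite fibres from such a transient graph.

The proof constructs finitely many permutations that imitate independent edge swaps outside a few exceptional regions, and uses separators to make those regions carry little current. We also show that finitely many independent samples of the diffuse measure cannot be used instead. The question for arbitrary bounded degree graphs remains open.
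\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wobbling groups and extensive amenability}

The \textbf{wobbling group} $W(X)$ of a metric space $X$ consists of the permutations $g$ of $X$ with $\sup_x d(x,gx)<\infty$. Connected graphs carry their path metric, and $\Pf(X)$ denotes the set of finite subsets of $X$.

An action $G\action X$ is \textbf{extensively amenable} if $\Pf(X)$ has a $G$-invariant mean which, for each finite $X_0\subseteq X$, gives full weight to the sets containing $X_0$. This property underlies the amenability of topological full groups of Cantor minimal systems \cite{JM}, of many groups acting on rooted trees \cite{JNS}, and of groups of interval exchanges of rational rank at most two \cite{JMMS}. For a transitive action of a finitely generated group, it is equivalent to the subexponential decay of $\E[2^{-|O_n|}]$, where $O_n$ is the inverted orbit of simple random walk \cite{JMMS}.

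We shall use the following consequence of the definition. It is obtained by approximating the mean by finitely supported probability measures, applying Day's convexity argument, and taking square roots.
\begin{itemize}
\item[(EA)] For all finite sets $\cS\subseteq G$ and $X_0\subseteq X$ and every $\eps>0$, there is a unit vector $f\in\ell^2(\Pf(X))$, supported on finitely many sets all containing $X_0$, such that $\|sf-f\|\le\eps$ for $s\in\cS$.
\end{itemize}

\subsection{The question and what is known}

Juschenko and de la Salle \cite{JS} asked for a description of the spaces on which the whole wobbling group acts extensively amenably. In view of the main theorem of \cite{Garban}, Question 5.2 of that paper reads as follows.

\begin{question}\label{q.main}
Let $X$ be a connected graph of bounded degree. Is $W(X)\action X$ extensively amenable if and only if $X$ is recurrent?
\end{question}

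The closest published results are these.
\begin{enumerate}
\item Recurrence implies extensive amenability \cite{JNS,JS}.
\item The action is not extensively amenable if $X$ contains an injective Lipschitz image of the infinite binary tree \cite{JS}. This hypothesis forces exponential growth. It is asked in \cite{JMMS} whether every action of polynomial growth is extensively amenable.
\item On every transient $X$, Garban \cite{Garban} uses the stirring process to construct a symmetric measure on permutations of uniformly bounded range for which $\E[2^{-|O_n|}]$ decays exponentially. This measure is diffuse, since each edge has its own randomness. Question \ref{q.main} asks for a finitely supported one.
\end{enumerate}

\subsection{Separators and main results}

We answer Question \ref{q.main} in every proper minor-closed class.

\begin{theorem}\label{th.minor}
Let $X$ be a connected graph of bounded degree that excludes some finite graph as a minor, for instance a planar graph. Then $W(X)\action X$ is extensively amenable if and only if $X$ is recurrent.
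\end{theorem}

Minors enter only through the following property. We write $\omega(S)=\sum_{x\in S}\omega(x)$.

\begin{definition}\label{d.sep}
A countable graph $Y$ has \textbf{$\ell^2$-separators}, with constant $\gamma$, if for every square-summable cost function $\omega:Y\to[0,\infty)$ and every finite measure $\nu$ on $Y$ there is a vertex set $S$ such that $\omega(S)\le\gamma\|\omega\|_2$ and every component of $Y\setminus S$ has measure at most $\nu(Y)/2$.
\end{definition}

Minor-free graphs have $\ell^2$-separators (Proposition \ref{pr.AST}). Theorem \ref{th.minor} therefore follows from item (1) above and from our main result.

\begin{theorem}\label{th.main}
Let $Y$ be a connected transient graph of bounded degree with $\ell^2$-separators. Let $X$ be a metric space, and suppose that there is a Lipschitz map $Y\to X$ whose fibres have bounded cardinality. Then $W(X)\action X$ is not extensively amenable.
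\end{theorem}

In particular, the dichotomy holds for every bounded degree graph with $\ell^2$-separators, and for every bounded degree graph quasi-isometric to one.

\begin{remark}
The graphs in Theorem \ref{th.minor} need not contain a transient tree; examples of this kind are discussed in \cite{CFG}. For a planar one, glue two binary trees of depth $3^k$ along their leaves, in mirror image, and substitute the result for each edge of generation $k$ of the infinite binary tree. Each substituted graph has resistance at most $2$, so the result is transient. A subtree contains at most one path across each of them, of length at least $3^k$, and is therefore recurrent. A proof of Theorem \ref{th.minor} must thus handle currents that spread out and reconverge.
\end{remark}

Since $\Z^3$ contains a transient subtree \cite{Thomassen}, Theorem \ref{th.main} also contains Conjecture 5.1 of \cite{Garban}, and with it a negative answer to the question in item (2).

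\begin{corollary}
For $d\ge3$, the action $W(\Z^d)\action\Z^d$ is not extensively amenable.
\end{corollary}

The natural approach to Question \ref{q.main} is to take finitely many independent samples of Garban's measure. Proposition \ref{pr.sample} shows that this fails already on a tree, so the permutations have to be designed.

\subsection{The idea of the proof}

Let $\theta$ be the unit current from a vertex $o$ to infinity. Every finite set $A\ni o$ satisfies
\begin{equation}\label{e.flux}
\sum_e\theta_e\bigl(\one_A(e^-)-\one_A(e^+)\bigr)=1 .
\end{equation}
Split the edges into finitely many matchings. Swapping the two ends of an edge changes the sign of its term. If the law of $A$ were invariant under all swaps, the contribution of each matching would have second moment at most $\sum_e\theta_e^2$. When $A$ contains a large ball, only the tail of this series matters, and \eqref{e.flux} cannot hold.

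Finitely many permutations give only part of this symmetry. We arrange the edges in nested classes and write the name of each class along the graph, so that short words in the generators can act on its subclasses independently. Almost invariance then gives the second moment bound outside a few exceptional classes, which depend on $A$. The total contribution of a class to \eqref{e.flux} is at most the current through its boundary, and separators make that current small.

Several ingredients are borrowed. Computing with commutators is Barrington's idea \cite{Barrington}, and hierarchical labels are familiar from tilings \cite{DRS}. We use a small-bias space in the sense of \cite{NN}, the detectability lemma and its converse \cite{AALV,AAV}, and the separator and division arguments of \cite{AST,Frederickson}. A bounded statistic defined by recursion along a tree also appears in the recent proof that Thompson's group $F$ is not amenable; see \cite{KL}.

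\smallskip
\noindent\emph{Organization.} Section \ref{s.gen} constructs the permutations and Section \ref{s.var} proves the second moment bound. Neither involves a graph. Section \ref{s.geo} builds the classes and proves Theorem \ref{th.main}. Section \ref{s.concl} treats random permutations and describes what remains open.

\section{Finitely many permutations acting on many classes}\label{s.gen}

\subsection{Blocks and addresses}

Fix an integer $D\ge1$ and a power of two $r$, and put $r_{-1}=1$ and $r_k=r^{2^k}$ for $k\ge0$. Throughout, $r$ is assumed to be large in terms of $D$. An \emph{absolute} constant depends on neither. We write $[n]=\{0,\dots,n-1\}$.

\begin{definition}
A \textbf{block} of rank $k\ge0$ is a copy of $\Z/r_k\Z$ together with an \textbf{address} $(\lambda_0,\dots,\lambda_k)$, where $\lambda_l\in[r_l]^D$. A \textbf{system} is a non-empty countable family of disjoint blocks in which no address is a proper prefix of another. Different blocks may have the same address.
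\end{definition}

The elements of the blocks are called \emph{positions}, and $P$ is the set of all positions. The \emph{nodes} are the proper prefixes of addresses. They form a tree rooted at the empty word $\varnothing$, and the depth $|v|$ of a node is its length. We say that $w$ is \emph{below} $v$ if $v$ is a prefix of $w$, allowing $w=v$.

For a node $v$ of depth $k$, let $P_v$ be the union of the blocks whose address begins with $v$. These blocks have rank at least $k$, so we may define
\[
\xi_v(p)=(p\bmod r_k,\ \lambda_k)\in[r_k]^{D+1}\qquad(p\in P_v),
\]
where $\lambda_k$ is taken from the block containing $p$. The \emph{items} at $v$ are the non-empty level sets of $\xi_v$ that lie in blocks of rank exactly $k$. The items at $v$ and the sets $P_w$, for $w$ a child of $v$, form a finite partition of $P_v$. We call them the \emph{parts} of $v$.

We write a symbol $\tape(p)\in\{0,1,\#\}$ at every position. In a block of rank $k$, put $\tape(0)=0$. For $p\ne0$ there are unique $0\le l\le k$ and $1\le j<r_l/r_{l-1}$ with $p\equiv jr_{l-1}\pmod{r_l}$. Put $\tape(p)=\#$ if $j=1$. If $2\le j\le D\log_2r_l+1$, let $\tape(p)$ be the $(j-1)$-th bit of $\lambda_l$. Otherwise put $\tape(p)=0$. There is room for all the bits because $r_l/r_{l-1}\ge\sqrt{r_l}$.

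If $l\le k$ and $r_{l-1}$ divides $p$, then
\begin{equation}\label{e.marker}
r_l\mid p\quad\Longleftrightarrow\quad\tape(p+r_{l-1})=\#\ \text{ and }\ \tape(p+2r_{l-1})\ne\#.
\end{equation}
The forward implication is clear. Conversely, if $\tape(p+r_{l-1})=\#$ and $r_l\nmid p$, then $r_l$ divides $p+r_{l-1}$, and so $\tape(p+2r_{l-1})=\#$.

\subsection{The generators}

The \emph{sites} are the elements of $P\times\{1,\dots,8\}$. For $g$ in the alternating group $A_8$ and $\phi:P\to\{0,1\}$, let $g[\phi]$ send $(p,i)$ to $(p,gi)$ when $\phi(p)=1$ and fix the other sites. Let $U$ send $(p,i)$ to $(p+1,i)$ for $i\le4$ and fix the other sites. Put $\tau=(12)(34)$. Our generators are
\[
g[1]\ \text{ and }\ Ug[1]U^{-1}\quad(g\in A_8\text{ an involution}),\qquad\tau[\one_{\tape=\#}],\qquad\tau[\one_{\tape=1}].
\]
They form a list $\cS$ whose length $N$ is an absolute constant. Each generator squares to the identity, preserves every block, and moves each site by at most one position.

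If $\phi$ is constant on blocks and $s\in\cS$, let $s^\phi$ act as $s$ on the blocks where $\phi=1$ and trivially elsewhere. Write $s_v=s^\phi$ for $\phi=\one_{P_v}$. Let $\Gamma_v$ be the finite abelian group generated by the permutations $\tau[\one_I]$, where $I$ runs over the parts of $v$.

\begin{lemma}\label{l.words}
There is an absolute constant $C_0$ with the following property. Let $v$ have depth $k$, and let $\chi(\xi_0,\dots,\xi_D)=\prod_j\chi_j(\xi_j)$ with $\chi_j:[r_k]\to\{0,1\}$. Put $\phi=\chi\circ\xi_v$ on $P_v$ and $\phi=0$ elsewhere. Then $\tau[\phi]$ is a word of length at most $r_k^{C_0}$ in the $s_v$, $s\in\cS$. If $\chi_0\equiv1$, the same holds for every $s^\phi$.
\end{lemma}

\begin{proof}
We restrict all permutations to the sites over $P_v$. The letter $C$ denotes absolute constants. For $\phi:P_v\to\{0,1\}$, let $\ell(\phi)$ be one plus the word length of $\tau[\phi]$.

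Since $A_8$ is simple, it is generated by involutions, and each $g\in A_8$ has the form $\prod_ih_i\tau h_i^{-1}$. Hence
\begin{equation}\label{e.conj}
g[\phi]=\prod_ih_i[1]\,\tau[\phi]\,h_i[1]^{-1}
\end{equation}
has length at most $C\ell(\phi)$. The element $\tau$ is a commutator $[g,h]$ in $A_4$, so $\tau[\phi\psi]=[g[\phi],h[\psi]]$. If $\iota=(15)(26)(37)(48)$, the product of the two generators $U\iota[1]U^{-1}$ and $\iota[1]$ sends $(p,i)$ to $(p+1,i)$ for $i\le4$. Conjugating $\tau[\phi]$ by this product shifts $\phi$ by one position. With sums taken modulo $2$, we obtain
\[
\ell(\phi+\psi)\le\ell(\phi)+\ell(\psi),\quad\ \ell(\phi\psi)\le C\max\{\ell(\phi),\ell(\psi)\},\quad\ \ell(\phi(\cdot+i))\le\ell(\phi)+4|i|.
\]
Multiplying along a balanced binary tree gives $\ell(\phi_1\cdots\phi_m)\le(2m)^C\max_j\ell(\phi_j)$.

Call a \emph{test} one of the functions $\one_{\tape(\cdot+i)=\#}$ or $\one_{\tape(\cdot+i)=1}$ with $|i|\le r_k$, or the complement of one. A test has $\ell\le Cr_k$. By \eqref{e.marker}, the indicator of a residue class modulo $r_k$ is a product of $2(k+1)$ tests. On that class the bits of $\lambda_k$ are at known offsets, so another $\log_2r_k$ tests prescribe the value of one coordinate of $\lambda_k$. Each factor of $\chi\circ\xi_v$ is thus a sum of at most $r_k^2$ products of at most $r_k$ tests. There are $D+1\le r_k$ factors, so $\ell(\phi)\le r_k^C$.

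If $\chi_0\equiv1$, then $\phi$ is constant on blocks. For $s=g[1]$ we have $s^\phi=g[\phi]$, and for $s=\tau[\psi]$ we have $s^\phi=\tau[\phi\psi]$. For $s=Ug[1]U^{-1}$, conjugate \eqref{e.conj} by $U$, which commutes with $\tau[\phi]$. In each case $s^\phi$ has length at most $C\ell(\phi)$.
\end{proof}

\subsection{Two spectral inequalities}

Fix a unitary representation of the group of permutations of the sites. Define the positive operators
\[
\Delta_v=\sum_{s\in\cS}\frac{1-s_v}2,\qquad\Sigma_v=\sum_{w\text{ child of }v}\Delta_w,\qquad\Pi_v=\frac1{|\Gamma_v|}\sum_{g\in\Gamma_v}g .
\]
Thus $\langle f,\Delta_vf\rangle=\frac14\sum_s\|f-s_vf\|^2$, and $\Pi_v$ is an orthogonal projection.

\begin{proposition}\label{pr.spectral}
There is an absolute integer $\alpha\ge3$ such that, with $L_k=r_k^\alpha$, every node $v$ of depth $k$ satisfies
\[
1-\Pi_v\le L_k\Delta_v\qquad\text{and}\qquad\min(1,\Sigma_v)\le L_k\Delta_v .
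\]
\end{proposition}

Note that $L_{k+1}=L_k^2$. The point is that $\alpha$ does not depend on $D$: the number of children may be an arbitrarily large power of the loss $L_k$.

\begin{proof}
Let $(g_\xi)_{\xi\in[n]^m}$ be commuting unitaries of square $1$, and let $\Pi=\prod_\xi(1+g_\xi)/2$. Choose independent uniform functions $\chi_j:[n]\to\{0,1\}$, and put $\chi(\xi)=\prod_j\chi_j(\xi_j)$ and $g^\chi=\prod_\xi g_\xi^{\chi(\xi)}$.

For non-empty $T\subseteq[n]^m$, the sum $\sum_{\xi\in T}\chi(\xi)$ is odd with probability at least $2^{-m}$. Indeed, slice $T$ by its last coordinate. By induction, the sum of the products of the first $m-1$ factors over a given non-empty slice is odd with probability at least $2^{1-m}$. On this event the total is odd with conditional probability $1/2$. Decomposing $f$ into joint eigenvectors, we deduce that
\[
\E\|f-g^\chi f\|^2\ge2^{2-m}\|f-\Pi f\|^2 .
\]
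If every $g^\chi$ is a word of length at most $\ell$ in the $s_v$, the left side is at most $4\ell^2\langle f,\Delta_vf\rangle$, and so $1-\Pi\le2^m\ell^2\Delta_v$.

Apply this, with Lemma \ref{l.words}, to the permutations $\tau[\one_I]$ for the level sets $I$ of $\xi_v$. They generate a group containing $\Gamma_v$. Apply it also, for each $s\in\cS$, to the restrictions of $s_v$ to the level sets of $\lambda_k$. These include $s_w$ for every child $w$. As $2^{D+1}\le r$, we get
\begin{equation}\label{e.gap}
1-\Pi_v\le r_k^{2C_0+1}\Delta_v,\qquad1-\prod_w\frac{1+s_w}2\le r_k^{2C_0+1}\Delta_v .
\end{equation}

Next, if $q_1,\dots,q_N$ are orthogonal projections and $M=q_N\cdots q_1$, then
\begin{equation}\label{e.DL}
N^{-2}\sum_i(1-q_i)\le1-M^*M\le N^2\sum_i(1-q_i).
\end{equation}
To see this, put $f_0=f$, $f_i=q_if_{i-1}$, $x_i=\|f_{i-1}-f_i\|$ and $y_i=\|f-q_if\|$. Then $\|f\|^2-\|Mf\|^2=\sum x_i^2$ and $y_i\le\|f-f_i\|\le x_1+\dots+x_i$. Both $x_i$ and $\|f-f_i\|$ are at most $y_i+\|f-f_{i-1}\|$, hence at most $y_1+\dots+y_i$. Now use Cauchy--Schwarz.

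Order $\cS$ and put $M_w=\prod_s(1+s_w)/2$. By \eqref{e.DL}, $M_w^*M_w\le e^{-\Delta_w/N^2}$. Operators attached to different children commute, so these inequalities can be multiplied. The operator $M=\prod_wM_w=\prod_s\prod_w(1+s_w)/2$ therefore satisfies
\[
\frac{\min(1,\Sigma_v)}{2N^2}\le1-e^{-\Sigma_v/N^2}\le1-M^*M\le N^3r_k^{2C_0+1}\Delta_v ,
\]
where the last step uses \eqref{e.DL} and \eqref{e.gap}. Any integer $\alpha\ge2C_0+3$ will do.
\end{proof}

\section{Proof of the second moment bound outside exceptional classes}\label{s.var}

\subsection{Truncated sums}

Suppose that the sites of a system are distinct points of a set $X$, and let permutations act on $\ell^2(\Pf(X))$. Bounded functions of $A\in\Pf(X)$ act by multiplication. Put
\[
u_p(A)=\one_A(p,1)-\one_A(p,2).
\]
The permutation $\tau[\phi]$ changes the sign of $u_p$ if $\phi(p)=1$ and preserves it otherwise.

Let $a:P\to[0,\infty)$ have finite support, and write $a(I)=\sum_{p\in I}a_p$. We assume that every node $v$ satisfies
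\begin{equation}\label{e.sigma}
\sigma_v^2:=\sum_{I\subseteq P_v}a(I)^2\le L_{|v|}^{-12},
\end{equation}
where $I$ runs over the items at all nodes below $v$. Define functions of $A$ by
\[
T_v=\sum_{I\text{ item at }v}\ \sum_{p\in I}a_pu_p+\sum_{w\text{ child of }v}J_w,\qquad J_v=T_v\,\one\{|T_v|\le L_{|v|}^{-5}\}.
\]
The recursion starts from $T_v=J_v=0$ whenever $a$ vanishes on $P_v$, which is the case for all but finitely many nodes. The inductions below start from these nodes as well, where all the claims are trivial. Note that $J_v$ is an odd function of $(u_p)_{p\in P_v}$.

Call $v$ \emph{bad} for $A$ if $|T_v(A)|>L_{|v|}^{-5}$. A finite set $Z$ of nodes is a \emph{cover} if every bad node is below some element of $Z$. Its \emph{cost} is $\sum_{z\in Z}L_{|z|}^{-5}$. Let $\kappa(A)$ be the least cost of a cover. If $Z$ is a cover in which no element is below another, unrolling the recursion gives
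\begin{equation}\label{e.unroll}
\Bigl|\sum_{p\notin\bigcup_{z\in Z}P_z}a_pu_p\Bigr|=\Bigl|J_\varnothing-\sum_{z\in Z}J_z\Bigr|\le L_0^{-5}+\operatorname{cost}(Z).
\end{equation}
The aim of this section is the following operator inequality.

\begin{proposition}\label{pr.cost}
Under assumption \eqref{e.sigma}, we have $\kappa\le e^{-L_0/4}+L_0^{-3}\Delta_\varnothing$.
\end{proposition}

In the rest of the section $v$ is a node of depth $k$, $L=L_k$, and $w$ runs over the children of $v$. We write $\overline F$ for the average of a function $F$ over $\Gamma_v$, and put
\[
R_v=\sum_{I\text{ item at }v}a(I)^2+\sum_wJ_w^2 .
\]
A uniform element of $\Gamma_v$ gives independent signs to the contributions of the parts of $v$ to $T_v$. By orthogonality and Hoeffding's inequality,
\begin{equation}\label{e.signs}
\overline{T_v^2}\le R_v,\qquad\overline{\one\{v\text{ bad}\}}\le\one\{R_v>L^{-11}\}+2e^{-L/2}.
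\end{equation}

\subsection{From the children to the parent}

\begin{lemma}\label{l.up}
Let $F$ be a function with $0\le F\le M$, and let $0<t\le1$.
\begin{enumerate}
\item[(a)] We have $F\le(1+t)\overline F+(2ML/t)\Delta_v$.
\item[(b)] Suppose that $F\le\psi(\Sigma_v)$, where $\psi$ is continuous and $\psi(x)\le c+c'x$ on $[0,1]$ for some $c,c'\ge0$. Then $F\le(1+t)c+2L(c'+M/t)\Delta_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be an orthogonal projection. The triangle inequality for $\|F^{1/2}f\|$, with $f=\Pi f+(1-\Pi)f$, gives
\[
F\le(1+t)\,\Pi F\Pi+\frac{2M}t(1-\Pi).
\]
For (a), take $\Pi=\Pi_v$. It commutes with $\overline F$, and $\Pi_vF\Pi_v=\overline F\,\Pi_v\le\overline F$. For (b), take for $\Pi$ the spectral projection of $\Sigma_v$ on $[0,1]$. Then $\Pi F\Pi\le c+c'\min(1,\Sigma_v)$ and $1-\Pi\le\min(1,\Sigma_v)$. In both cases Proposition \ref{pr.spectral} finishes the proof.
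\end{proof}

In the next lemma the coefficient of $\sigma_v^2$ stays bounded however many levels lie below $v$. This is why finite energy, with no margin, will be enough.

\begin{lemma}\label{l.moment}
We have $J_v^2\le c_k\sigma_v^2+L^{-7}\Delta_v$, where $c_k=\prod_{l\ge k}(1+1/L_l)^2\le2$.
\end{lemma}

\begin{proof}
Let $F=\min(R_v,L^{-10})$, so that $\overline{J_v^2}\le F$ by \eqref{e.signs}. By induction, $F\le R_v\le c_{k+1}\sigma_v^2+L^{-14}\Sigma_v$. Both parts of Lemma \ref{l.up}, with $M=L^{-10}$ and $t=1/L$, give
\[
J_v^2\le(1+1/L)F+2L^{-8}\Delta_v,\qquad F\le(1+1/L)c_{k+1}\sigma_v^2+4L^{-8}\Delta_v .
\]
Hence $J_v^2\le c_k\sigma_v^2+10L^{-8}\Delta_v$.
\end{proof}

\subsection{Bad nodes are rare}

\begin{lemma}\label{l.tail}
We have $\one\{v\text{ bad}\}\le e^{-L/3}+6L\Delta_v$.
\end{lemma}

\begin{proof}
For each child $w$ we have $L^{12}J_w^2\le L^{-8}\le1$. By Lemma \ref{l.moment},
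\[
e^{L^{12}J_w^2}\le1+2L^{12}J_w^2\le1+4L^{12}\sigma_w^2+\Delta_w\le\exp(4L^{12}\sigma_w^2+\Delta_w).
\]
The operators $J_w$ and $\Delta_w$ involve only the sites over $P_w$, so they commute with those of the other children. Multiplying the inequalities and using \eqref{e.sigma}, we get $e^{L^{12}R_v}\le e^{4+\Sigma_v}$.

Thus $F=\one\{R_v>L^{-11}\}$ satisfies $F\le e^{4-L+\Sigma_v}$. Lemma \ref{l.up}(b) with $t=1$ gives $F\le2e^{5-L}+2L\Delta_v$. By Lemma \ref{l.up}(a) and \eqref{e.signs},
\[
\one\{v\text{ bad}\}\le2F+4e^{-L/2}+2L\Delta_v\le e^{-L/3}+6L\Delta_v.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr.cost}]
Let $\kappa_v$ be the least cost of covering the bad nodes below $v$ by nodes below $v$. We prove by induction that $\kappa_v\le e^{-L/4}+L^{-3}\Delta_v$. We have
\[
\kappa_v\le L^{-5}\one\{v\text{ bad}\}+F,\qquad F=\min\Bigl(L^{-5},\sum_w\kappa_w\Bigr).
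\]
There are at most $L^D$ children, so $F\le L^De^{-L^2/4}+L^{-6}\Sigma_v$. Lemma \ref{l.up}(b) with $t=1$ and Lemma \ref{l.tail} give
\[
\kappa_v\le e^{-L/3}+2L^De^{-L^2/4}+10L^{-4}\Delta_v ,
\]
which implies the claim because $r$ is large in terms of $D$.
\end{proof}

\section{Separators and the characterization of extensive amenability}\label{s.geo}

\subsection{Minor-free graphs have $\ell^2$-separators}

For planar graphs, see \cite{Djidjev}. The proof below is the argument of Alon, Seymour and Thomas \cite{AST}, with costs in place of cardinalities.

\begin{proposition}\label{pr.AST}
A countable graph with no $K_h$ minor has $\ell^2$-separators with constant $2h^2$.
\end{proposition}

\begin{proof}
It suffices to treat finite graphs, since a pointwise limit of separators along an exhaustion is a separator. If $\omega=0$ we remove everything, so assume $\|\omega\|_2=1$. Call a set \emph{heavy} if it carries more than half of $\nu$. Any two heavy sets meet. Suppose that the complement of every set of cost at most $2h^2$ has a heavy component.

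Consider tuples $(H;C_1,\dots,C_j)$ of disjoint connected sets with the following properties: $H$ is heavy; the $C_i$ are pairwise adjacent; the set $\partial H$ of outside neighbours of $H$ lies in $\bigcup C_i$; and $\omega(\partial H\cap C_i)\le2h$ for each $i$. There is such a tuple with $j=0$, and always $j<h$. Choose one with $|H|$ minimal, and discard the $C_i$ that are not adjacent to $H$. If $S\subseteq H$ has cost at most $2h$, then $\partial H\cup S$ has cost at most $2h^2$, so $H\setminus S$ has a heavy component $H_S$.

For $x\in H$, let $d_i(x)$ be the least cost of a path in $H$ from a neighbour of $C_i$ to $x$, both ends included. Suppose that some $x$ has $d_i(x)\le2$ for all $i$. The union $C_{j+1}$ of $x$ and the corresponding paths has cost at most $2h$. Then $(H_{C_{j+1}};C_1,\dots,C_{j+1})$ contradicts minimality.

So every $x\in H$ has $d_i(x)>2$ for some $i$. For $t_i\in(0,1]$, put
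\[
B_i=\{x\in H:d_i(x)-\omega(x)<t_i\},\qquad S_i=\{x\in B_i:d_i(x)\ge t_i\}.
\]
The average of $\omega(S_i)$ over $t_i$ is at most $\sum\omega(x)^2=1$, so we can fix $t_i$ with $\omega(S_i)\le1$. The set $B_i$ contains all neighbours of $C_i$ in $H$, and $C_i\cup B_i$ is connected. Every neighbour in $H$ of a vertex of $B_i\setminus S_i$ lies in $B_i$.

Take $x\in H_{S_1\cup\dots\cup S_j}$ and $i$ with $d_i(x)>2$. Then $x\notin B_i$, because $\omega\le1$. The set $H_{S_i}$ is connected, contains $x$ and avoids $S_i$, so it is disjoint from $B_i$. Its neighbours in $C_i\cup B_i$ all lie in $S_i$. Replacing $H$ by $H_{S_i}$ and $C_i$ by $C_i\cup B_i$ again contradicts minimality.
\end{proof}

\subsection{Cells and currents}

We now begin the proof of Theorem \ref{th.main}. We use three elementary facts about graphs of degree at most $d$.
\begin{enumerate}
\item[(F1)] A connected graph with at least $n$ vertices can be partitioned into connected \emph{cells} of size between $n$ and $(d+1)n$. In the finite case, repeatedly cut off a minimal subtree with at least $n$ vertices from a rooted spanning tree, and add the remainder to the last cell. The infinite case follows by compactness.
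\item[(F2)] The vertices of a finite connected graph can be listed so that consecutive ones are at distance at most $3$. Traverse a spanning tree depth first, recording vertices of even depth at their first visit and the others at their last.
\item[(F3)] If $Y$ has $\ell^2$-separators with constant $\gamma$, the adjacency graph of any family of disjoint connected cells of size at most $n$ has them with constant $\gamma\sqrt n$. Give each vertex the cost of its cell (zero if it has none), put the measure of each cell on one of its vertices, and remove the cells that meet the separator.
\end{enumerate}

Let the given map $\pi:Y\to X$ be at most $n$-to-one. Partition $Y$ by (F1) into cells of bounded size at least $17n$. The images of any $j$ cells contain at least $17j$ points. By Hall's marriage theorem we can choose $17$ points in the image of each cell, all distinct. The graph of cells is connected, transient, of bounded degree, and has $\ell^2$-separators. Replacing $Y$ by this graph, we may assume that there are distinct points
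\begin{equation}\label{e.points}
x_{y,i}\in X\quad(y\in Y,\ 0\le i\le16),\qquad d_X(x_{y,i},x_{y',i'})\le C\,(1+d_Y(y,y')).
\end{equation}
From now on $d$ bounds the degrees of $Y$, and $\gamma$ is its separator constant.

Fix $o\in Y$. Let $\cG$ be the voltage of the unit current $\theta$ from $o$ to infinity, and let $\rho=\cG(o)$. Orient the edges so that $\theta_e=\cG(e^-)-\cG(e^+)\ge0$. By transience, $\sum_e\theta_e^2=\rho<\infty$, and $\cG$ is a limit in energy of finitely supported functions with values in $[0,\rho]$; see \cite[Chapter 2]{LP}. Define the \emph{flux} of a vertex set $Q$ by
\[
b(Q)=\one_{o\in Q}+\sum\{\theta_e:e\text{ has exactly one end in }Q\}.
\]
The flux is countably subadditive. The restriction of $\theta$ to the edges with tail in $Q$ has a divergence of $\ell^1$ norm $b(Q)$. Hence every finitely supported function $\varphi$ satisfies
\begin{equation}\label{e.div}
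\Bigl|\sum_{e^-\in Q}\theta_e\bigl(\varphi(e^-)-\varphi(e^+)\bigr)\Bigr|\le b(Q)\|\varphi\|_\infty .
\end{equation}
It follows that
\begin{equation}\label{e.energy}
\sum_{e^-\in Q}\theta_e^2\le\rho\,b(Q),\qquad\text{and}\qquad\sum_{e^-\in Q}\theta_e\le d\,|Q|\,b(Q)\quad\text{if $Q$ is finite.}
\end{equation}
For the first bound, approximate $\cG$. For the second, note that when $Q$ is finite \eqref{e.div} holds for all bounded $\varphi$. Taking $\varphi=\one\{\cG\ge\cG(e^-)\}$ makes every term non-negative and gives $\theta_e\le b(Q)$.

\subsection{Dividing the current}

We shall take for $D$ an absolute constant, specified in the next subsection. We take $r$ large in terms of $D,d,\gamma$ and $\rho$. A \emph{class of depth $k$} is a family of disjoint connected sets, called \emph{pieces}, each with at least $r_k$ vertices, whose fluxes add up to at most $2L_k^{-14}$. For $k=0$ we use instead the single piece $Y$, whose flux is $1$.

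\begin{lemma}\label{l.divide}
The union of a class of depth $k$ can be partitioned into at most $L_k^{330}$ classes of depth $k+1$ and a family of finite connected \emph{terminal sets}, each with at least $r_k$ vertices, in such a way that the edges with tail in a terminal set carry total current at most $L_k^{330}$.
\end{lemma}

\begin{proof}
Write $L=L_k$ and $\eta=L_{k+1}^{-14}=L^{-28}$. Declare terminal the pieces with fewer than $r_{k+1}$ vertices. Cut the others into cells of size between $r_{k+1}$ and $(d+1)r_{k+1}$, and give a cell $c$ the cost $\omega(c)=b(c)$. Since $L\ge r_k^3$,
\[
\|\omega\|_2^2\le2+4d(d+1)r_{k+1}\rho\le L .
\]
By (F3), every family of these cells has $\ell^2$-separators with constant at most $L$.

To \emph{split} a connected union of cells $Q$ according to a measure, take a separator $S$ with $\omega(S)\le L\|\omega|_Q\|_2$, and replace $Q$ by the individual cells of $S$ and the components of $Q\setminus S$. The cells of $S$ are never split again. This operation increases the sum of the fluxes by at most $2\omega(S)$. Initially that sum is at most $1$.

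In the first phase we split, in successive rounds, every $Q$ with $\|\omega|_Q\|_2^2>L^{-60}$ according to the measure $\omega^2$. There are at most $61\log_2L+1$ rounds. Each involves at most $L^{61}$ splits, and each separator costs at most $L^{3/2}$. At the end the sum of the fluxes is at most $L^{63}$. Every later separator costs at most $L^{-29}\le\eta/4$.

In the second phase we split, in successive rounds, every remaining component $Q$ with $b(Q)>\eta$. We use the measure that assigns to a cell its contribution to $b(Q)$. The new components have flux at most $b(Q)/2+\eta/4\le\frac34b(Q)$. There are therefore at most $\log_{4/3}(L^{91})+1\le220\log_2L+1$ rounds. Each round at most doubles the sum of the fluxes, so the final sum is at most $L^{300}$.

The resulting sets of flux greater than $\eta$ are single cells, and we declare them terminal. By \eqref{e.energy}, the edges with tail in a terminal set carry total current at most $d(d+1)r_{k+1}(L^{300}+1)\le L^{330}$. The other sets are connected, have at least $r_{k+1}$ vertices and have flux at most $\eta$. Enumerate them and group them greedily, closing a group when its fluxes add up to at least $\eta$. This gives at most $L^{300}/\eta+1\le L^{330}$ classes of depth $k+1$.
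\end{proof}

Applying the lemma repeatedly, starting from $Y$, gives a tree of classes. It has at most $\prod_{l<k}L_l^{330}\le L_k^{330}$ classes of depth $k$. The union $V_z$ of a class $z$ of depth $k\ge1$ satisfies
\begin{equation}\label{e.class}
b(V_z)\le2L_k^{-14},\qquad\sum_{e^-\in V_z}\theta_e^2\le2\rho L_k^{-14}.
\end{equation}
In particular, the tail of every edge with $\theta_e>0$ lies in a terminal set at some finite depth.

\subsection{The permutations of $X$}

\emph{Blocks.} List each terminal set of a class of depth $k$ as in (F2). Cover the list by segments of $r_k$ consecutive terms, using each vertex at most twice. Turn each segment $y_0,\dots,y_{r_k-1}$ into a block of rank $k$, with the cyclic order $y_0,y_2,y_4,\dots,y_5,y_3,y_1$. Adjacent positions then lie over vertices at distance at most $6$. For each vertex $y$ of a terminal set, choose one position $p(y)$ over it. The \emph{mass} of a block is the sum of $\theta_e$ over the edges $e$ for which $p(e^-)$ is in the block.

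\emph{Addresses.} Put $\delta_k=L_k^{-674}$. In a class of depth $k$, let each of its rank $k$ blocks of mass greater than $\delta_k$ form a group by itself. Group the remaining ones greedily into groups of mass at most $2\delta_k$. The groups and the child classes together number at most $L_k^{1005}$. Take
\[
D=1005\,\alpha ,
\]
and give them distinct labels in $[r_k]^D$. The address of a block is the sequence of labels of the classes of depth $1,\dots,k$ containing it, followed by the label of its group. This defines a system. Each of its nodes $z$ is a class, and $p(y)\in P_z$ if and only if $y\in V_z$.

\emph{Sites.} Partition the edges of $Y$ into $2d$ matchings. For each matching $m$ we place the sites in $X$ as follows. The at most two positions over $y$ receive the points $x_{y,1},\dots,x_{y,8}$ and $x_{y,9},\dots,x_{y,16}$. There is one exception: if $y=e^-$ for an edge $e$ of $m$, the sites $(p(y),1)$ and $(p(y),2)$ are placed at $x_{e^-,0}$ and $x_{e^+,0}$. The placement is injective because $m$ is a matching.

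Let $\cS_m$ be the resulting list of generators, extended by the identity to the rest of $X$. By \eqref{e.points}, $\cS_m\subseteq W(X)$.

\subsection{Proof of Theorem \ref{th.main}}

Choose a finite set $Y_0\ni o$ such that $\sum\theta_e^2\le L_0^{-14}$, where the sum is over the edges not contained in $Y_0$. Suppose that $W(X)\action X$ is extensively amenable. Let $f$ be given by (EA) for the finite set $\bigcup_m\cS_m$, for $X_0=\{x_{y,0}:y\in Y_0\}$ and for $\eps=L_0^{-2}$.

For $A$ in the support of $f$, put $\varphi_A(y)=\one_A(x_{y,0})$. Call an edge \emph{active} if $\theta_e>0$ and $\varphi_A(e^-)\ne\varphi_A(e^+)$ for some such $A$. There are finitely many active edges, and none is contained in $Y_0$.

Fix a matching $m$. Put $a_{p(e^-)}=\theta_e$ for its active edges, and $a_p=0$ at all other positions. For these edges $u_{p(e^-)}(A)=\varphi_A(e^-)-\varphi_A(e^+)$. We check \eqref{e.sigma}. An item in a block of rank $l$ and mass greater than $\delta_l$ is a single position. Every other item at depth $l$ has $a(I)\le2\delta_l$, and the total mass at depth $l$ is at most $L_l^{660}$. Hence those other items contribute at most $2L_l^{-14}$ in total. By \eqref{e.class} and the choice of $Y_0$, every node $z$ of depth $k$ satisfies
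\[
\sigma_z^2\le(2\rho+1)L_k^{-14}+\sum_{l\ge k}2L_l^{-14}\le L_k^{-12}.
\]

Let $\kappa_m$ be the cost function for the matching $m$. Proposition \ref{pr.cost} gives
\[
\sum_m\langle f,\kappa_mf\rangle\le2d\bigl(e^{-L_0/4}+NL_0^{-3}\eps^2\bigr)<L_0^{-5}.
\]
So some $A$ in the support of $f$ has $\sum_m\kappa_m(A)<L_0^{-5}$. Take the union of optimal covers for the $2d$ matchings, and delete the elements that are strictly below another element. The resulting set $Z$ is a cover for every matching and has cost less than $L_0^{-5}$. In particular, it does not contain the root.

Since $\varphi_A$ has finite support and $\varphi_A(o)=1$,
\[
1=\sum_e\theta_e\bigl(\varphi_A(e^-)-\varphi_A(e^+)\bigr).
\]
By \eqref{e.unroll}, the edges of one matching with tail outside $\bigcup_{z\in Z}V_z$ contribute at most $2L_0^{-5}$. By \eqref{e.div} and \eqref{e.class}, the edges with tail in $V_z$ contribute, over all matchings together, at most $2L_{|z|}^{-14}\le L_{|z|}^{-5}$. The sets $V_z$, $z\in Z$, are disjoint. Therefore
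\[
1\le4d\,L_0^{-5}+\operatorname{cost}(Z)\le(4d+1)L_0^{-5},
\]
which is false for large $r$. This proves Theorem \ref{th.main}, and with it Theorem \ref{th.minor}.\qed

\section{Concluding remarks and the remaining question}\label{s.concl}

We first show that sampling from the diffuse measure cannot replace the construction above. Let $X$ be the rooted binary tree in which each edge of generation $j$ has been replaced by a path of length $\lceil(3/2)^j\rceil$. It is transient because $\sum_j(3/4)^j<\infty$. Colour its edges properly with three colours, using the third only on edges that touch a vertex of degree three. Let $\iota_1,\iota_2,\iota_3$ be the involutions that swap the ends of all edges of one colour. They generate a transitive group.

Recall that a sample of the measure in \cite[Section 4.2]{Garban} is obtained by running, for a fixed finite time and one matching after another, independent Poisson clocks that swap the ends of edges.

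\begin{proposition}\label{pr.sample}
Let $g_1,\dots,g_q$ be independent samples of this measure on $X$. Almost surely, the action of $\langle g_1,\dots,g_q,\iota_1,\iota_2,\iota_3\rangle$ on $X$ is extensively amenable.
\end{proposition}

\begin{proof}
Fix $n$. Call a segment of $2n$ vertices of one of the paths \emph{quiet} if it is at distance at least two from the ends of the path, and no clock rings, in any sample, on an edge touching it. Well separated segments are quiet independently, with probability bounded below in terms of $n$ and $q$. By Borel--Cantelli, for all large $j$ each of the $2^j$ paths of generation $j$ contains a quiet segment. Choose one in each, and let $A$ be the finite set of vertices on the root's side of their midpoints.

If $g$ is a word of length less than $n$ in $\iota_1,\iota_2$, then $gA$ agrees with $A$ outside the chosen segments. Every edge leaving $gA$ thus touches a quiet segment, so $gA$ is fixed by $g_1,\dots,g_q$ and by $\iota_3$. Take $g$ uniform among the $2n-1$ reduced words of length less than $n$. The law of $gA$ is then invariant under $\iota_1$ and $\iota_2$ up to $O(1/n)$ in total variation. Letting $n$ and $j$ tend to infinity gives the required mean.
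\end{proof}

We have not answered Question \ref{q.main} for all graphs, and our results say nothing about the amenability of the interval exchange group. Separators were used only in Lemma \ref{l.divide}, where they allow an exceptional class to be discarded at the price of its flux. We do not expect such a division to exist when the current must cross large subdivided complete bipartite graphs, as in \cite[Section 7]{CFG}. There one would have to reroute the current around the exceptional classes. A first step would be an answer to the following purely electrical question.

\begin{question}
Let $X$ be a transient graph of bounded degree, and let $M\ge1$. Can its edges be coloured with finitely many colours so that deleting any $M$ colour classes leaves a transient component? Can the number of colours be taken polynomial in $M$?
\end{question}

\end{document}
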